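# Double exponential growth of curvature and perimeter for smooth vortex patches without boundary

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a solution of the unforced two-dimensional Euler equations, on the plane and on the cylinder, consisting of four disjoint $C^\infty$ vortex patches. The curvature and the perimeter of a patch grow double exponentially in time, and the distance between two patches decays double exponentially. Thus the double exponential bounds of the global regularity theory are attained without a solid boundary or an external strain.

## 1. Introduction

A *patch solution* of the Euler equations has vorticity $\sum_j\theta_j\mathbf 1_{\Omega_j(t)}$, where the $\Omega_j$ are finitely many bounded domains with disjoint closures. Chemin [6] and Bertozzi–Constantin [3] proved that smooth boundaries stay smooth. Ambrose, Hadadifard and Kelliher [1] extended the $C^{1,\varepsilon}$ theory to the cylinder $(\mathbb R/\mathbb Z)\times\mathbb R$. The method gives $\|\nabla u(t)\|_\infty\le Ce^{Ct}$. Consequently curvature, perimeter and the inverse distance between patches grow at most double exponentially.

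The question is whether such growth actually occurs. The best results we know of are the following.

* **With a wall.** Kiselev and Li [16], building on Kiselev–Šverák [17], obtained double exponential growth of curvature for patches touching a solid boundary.
* **With an external strain.** Denisov [10] obtained double exponential merging of two patches in the plane by adding a tailored log-Lipschitz velocity field. He asked whether this field could be made smooth, and remarked that it was hard to imagine removing it.
* **Perimeter.** After [7, 9], Drivas, Elgindi and Jeong [11] proved linear growth for all time in the plane. Brownfield [4] did so for a simply connected patch. We know of no faster rate, even with a wall.
* **Smooth vorticity.** Chen and Zhang [5] obtained double exponential growth of the vorticity gradient in the plane, for a solution with infinite energy and unbounded velocity.

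Write $E^*$ for the reflection of a set $E$ in the axis $x=0$.

**Theorem 1.** *On $\mathbb R^2$, and also on $(\mathbb R/\mathbb Z)\times\mathbb R$, there exist $\theta,c>0$ and bounded simply connected $C^\infty$ domains $D_0,\Omega_0$ with the following properties. The sets $D_0,D_0^*,\Omega_0,\Omega_0^*$ have disjoint closures, and the Euler solution with initial vorticity*
$$\theta(\mathbf 1_{D_0}-\mathbf 1_{D_0^*})-(\mathbf 1_{\Omega_0}-\mathbf 1_{\Omega_0^*})$$
*satisfies, for every sufficiently large $t$,*
$$\max_{\partial\Omega_t}|\text{curvature}|\ge e^{e^{ct}},\qquad \operatorname{length}(\partial\Omega_t)\ge e^{e^{ct}},\qquad \operatorname{dist}(\Omega_t,\Omega_t^*)\le e^{-e^{ct}}.$$

The solution has compactly supported vorticity and finite energy. All three upper bounds are therefore sharp, up to the constant in the exponent. Our merging patches are mirror images of opposite sign, whereas Denisov's are centrally symmetric and of equal sign. We do not settle the case of a single patch.

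**Outline.** The strong patches $D_t,D_t^*$ form a translating pair whose rear stagnation point is hyperbolic, a geometry also used in [5, 8, 15]. We place a tiny patch $\Omega_t$ near this point. If an arc of $\partial\Omega_t$ follows the stable manifold, then $\Omega_t$ fills a corner over many scales. Such a corner increases the strain in proportion to the number of scales [2, 17]. Denisov [10] proposed this scenario and observed that it calls for a fixed point argument.

The stable manifold depends on the whole future of the solution. We construct the arc and the solution together, by Schauder's theorem and a Lyapunov–Perron formula (§§3–5). Particles leave the arc at both ends, and we only need to control their positions afterwards. We then prove that the arc is $C^\infty$, using an exact complexification of the particle flow (§6). Small ripples on the arc produce the perimeter growth (§7).

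**Classical tools.** We use Yudovich's theory [18, Ch. 8] and two standard facts.

**(C1)** The velocity of a bounded $C^{1,1/2}$ patch is Lipschitz, and its restriction to the boundary is $C^{1,1/2}$. The bounds depend only on the size and $C^{1,1/2}$ character of the patch [18, §8.3].

**(C2)** For $k\ge2$, the map from an embedded closed $H^k$ curve to the patch velocity on that curve is smooth from $H^k$ to $H^k$. (This follows from the analytic dependence of the Cauchy singular integral on the curve.) Higher regularity of the boundary persists forward and backward in time [6], also in the presence of an external field that is smooth near the patch.

**Conventions.** We rescale the cylinder to have period $\pi$. Let $\mathbb H=\{x>0\}$ in the plane and $\mathbb H=\{0<x<\pi/2\}$ in the cylinder. A vorticity that is odd in $x$ is described by its restriction $\omega$ to $\mathbb H$. Its velocity is $\nabla^\perp\int_{\mathbb H}\mathsf G(z,z')\omega(z')\,dz'$, where $\mathsf G$ is the Dirichlet Green function of $\Delta$ and $\nabla^\perp=(-\partial_y,\partial_x)$. We write $z=(x,y)=x+iy$ and $J=\operatorname{diag}(-1,1)$.

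Unless stated otherwise, $C$, $c$ and the constants in $O(\cdot)$ and $\simeq$ are absolute. Four parameters are chosen in this order:
$$\nu\ \text{small},\qquad \delta\ \text{small},\qquad M\ \text{large (in particular }M^{-\nu}\le\delta),\qquad \ell_0\ \text{large}.$$

## 2. The strong patch

The strong patch must never shed vorticity toward the stagnation point. We ensure this by solving for it backward from $t=\infty$.

**Proposition 2.** *There are absolute constants $r_0\in(0,\frac1{10})$ and $C_0\le10^{-3}/r_0$, and for each large $M$ there are $\theta>0$ and a small $\epsilon_0>0$, with the following property. Let $\varpi(t)$, $t\ge0$, be weak-\* continuous in $t$ and compactly supported in $\overline{\mathbb H}\cap\{y\ge-r_0\}$, locally uniformly in $t$. Assume $0\le\varpi\le1$ and*
$$\int\varpi(t)\le\epsilon_0,\qquad F[\varpi](t):=\int\frac{x\,\varpi(t,z)}{(1+|z|)^3}\,dz\le\frac{\epsilon_0}{(1+t)^3}.\tag{2.1}$$
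*Then there are simply connected $C^\infty$ domains $D_t\Subset(0,1)\times(-1,-\frac12)$ such that the velocities $v$ of $\theta\mathbf 1_{D_t}$ and $w$ of $-\varpi$ satisfy:*

1. *$D_t$ is transported by $v+w-(v+w)(t,0)$.*
2. *For $|z|\le2r_0$ we have $|v(t,z)-v(t,0)-\sigma(t)Jz|\le C_0M|z|^2$, where $2M\le\sigma(t)\le3M$.*
3. *For $y\ge r_0$ we have $v_2(t,z)-v_2(t,0)\ge20$.*
4. *If $\varpi_j\to\varpi$ weak-\* with uniformly bounded supports, both locally uniformly in $t$, then $v_j\to v$ and $\sigma_j\to\sigma$ locally uniformly.*

*Proof.* **Step 1: a point vortex.** A vortex of circulation $2\pi$ at $(x_c,0)$, with $x_c=\pi/8$, moves downward with a speed $U_0>0$. In the co-moving frame its velocity $\mathsf v$ satisfies $\mathsf v_2+i\mathsf v_1=U_0(1-1/Q(z))$, where
$$Q=\frac{x_c^2-z^2}{4x_c^2}\quad\text{(plane)},\qquad Q=\frac{\sqrt2\cos2z-1}{2}\quad\text{(cylinder)}.$$
In both cases $Q(iy)$ has positive derivative for $y>0$ and equals $1$ at some $y_*\in(0.6,0.7)$. Also $|Q(x+iy)|\ge Q(iy)$ for $y\ge y_*$. Hence $(0,y_*)$ is a stagnation point with velocity gradient $\sigma_*J$, $\sigma_*>0$, and $\mathsf v_2\ge c\min(y-y_*,1)$ for $y\ge y_*$.

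Move this point to the origin and multiply the circulation by $5M/(2\sigma_*)$. Then 2 and 3 hold with room to spare, for suitable $C_0,r_0$ and all large $M$. They therefore hold for every patch of the same circulation lying close enough to the vortex. For the rest of the proof we rescale time so that the circulation is $2\pi$, and allow constants to depend on $M$.

**Step 2: a steady patch** (compare [14]). Consider the patch
$$D=\{(x_c,Y)+\varepsilon re^{i\vartheta}:r^2<1+2\eta(\vartheta)\},\qquad \textstyle\int\eta=0,$$
with vorticity $2/\varepsilon^2$. Let $\psi$ be its stream function, $\Psi(\eta)=\psi|_{\partial D}$ and $\mathsf x(\eta)=(x-x_c)|_{\partial D}$. If $\dot Y=-U$, the patch equation is
$$\varepsilon^2\partial_t\eta=-\partial_\vartheta[\Psi(\eta)+U\mathsf x(\eta)].$$

Take $U=-|D|^{-1}\int_D\partial_x\psi$. Only the regular part of $\mathsf G$ contributes to this average. So $U$, and the bracket modulo constants, are smooth in $(\eta,\varepsilon)$ down to $\varepsilon=0$. At $(0,0)$ the derivative of the bracket in $\eta$ is the Fourier multiplier $1-1/|n|$.

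The implicit function theorem, on even $H^3$ functions with modes $|n|\ge2$, gives $\eta_*=O(\varepsilon)$ with $\Psi+U\mathsf x=c_0+c_1\cos\vartheta$. Our choice of $U$ gives $\oint_{\partial D}(\Psi+U\mathsf x)\,dy=0$, so $c_1=0$. Thus $\eta_*$ is steady, with a speed $U_*$. The nonvanishing co-moving velocity is tangent to $\partial D$, so (C2) and induction give $\eta_*\in C^\infty$. Let $y_\varepsilon$, which is close to $y_*$, be the height of its stagnation point above the center.

**Step 3: the linearization.** Write $\eta=\eta_*+g$ with $g$ in
$$\mathcal H^k=\{g\in H^k:\textstyle\int g=\int g\sin\vartheta=0\}.$$
From now on choose $U$ so that the bracket has no $\cos\vartheta$ component. This preserves the constraints. The linearized operator is
$$\mathcal Lg=-\varepsilon^{-2}\partial_\vartheta\big(\mathsf Lg+U'(g)\mathsf x_*\big),\qquad \mathsf L=\Psi'(\eta_*)+U_*\mathsf x'(\eta_*).$$
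Here $\mathsf x_*=\mathsf x(\eta_*)$ and $U'$ is a linear functional. The operator $\mathsf L$ is multiplication by a smooth $p>0$, plus the symmetric operator of order $-1$ with kernel $2\mathsf G$.

Invariance under vertical translation gives $\mathsf L\partial_\vartheta\mathsf x_*=0$. Hence the linear flow conserves both terms of
$$Q_0(g)=\langle\mathsf Lg,g\rangle+\varepsilon^{-2}\langle\mathsf x_*,g\rangle^2.$$
As $\varepsilon\to0$ this form tends to $2\pi\sum_{n\ne0}(1-1/|n|)|\hat g_n|^2+\langle\cos\vartheta,g\rangle^2$, which is coercive on $\mathcal H^0$. Fix a small $\varepsilon$, and let constants depend on it.

The conserved form $Q_k(g)=\sum_{j\le k}Q_0(\mathcal L^jg)$ defines a norm $|g|_k$ equivalent to that of $\mathcal H^k$. Its bilinear form is $\varepsilon^{-4k}\int p^{2k+1}\partial^kg\,\partial^k\tilde g$ plus a form bounded on $H^k\times H^{k-1}$. Integration by parts gives
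$$|Q_k(g,\mathsf a\,\partial_\vartheta g)|\le C_k\|\mathsf a\|_{H^k}|g|_k^2\qquad(k\ge2).\tag{2.2}$$

**Step 4: the forced problem.** Put $\hat w=w-w(t,(0,-y_\varepsilon))$. For $z\in[0,1]\times[-1,-\frac12]$, $y'\ge-r_0$ and $j\ge2$, we have $|\nabla_z^j\mathsf G(z,z')|\le C_jx'(1+|z'|)^{-3}$. So every $C^k$ norm of $\hat w$ on this rectangle is at most $C_kF$.

Property 1 amounts to adding the stream function of $\hat w$ to the bracket and setting $\dot Y=-U-(v_2+\hat w_2)(t,0)$. By (C2), for small $|g|_k$,
$$\partial_tg=\mathcal Lg+\mathsf a\,\partial_\vartheta g+\mathsf f,\qquad \|\mathsf a\|_{H^k}\le C_k(|g|_k+F),\quad\|\mathsf f\|_{H^k}\le C_k(|g|_k^2+F).$$
As functions of $(g,Y)$, $\mathsf a$ is $C_k$-Lipschitz and $\mathsf f$ is $C_k(|g|_k+F)$-Lipschitz. By (2.2) and $\|w\|_\infty\le C\sqrt{\epsilon_0}$,
$$\Big|\frac d{dt}|g|_k\Big|\le C_k(|g|_k^2+F),\qquad \dot Y=\sigma_\varepsilon(Y+y_\varepsilon)+O\big(|Y+y_\varepsilon|^2+|g|_2+\sqrt{\epsilon_0}\big),$$
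where $\sigma_\varepsilon>0$.

Solve backward from $g(T)=0$, $Y(T)=-y_\varepsilon$. For small $\epsilon_0$, a continuity argument gives, on $[0,T]$,
$$|g|_3\le C\epsilon_0(1+t)^{-2},\qquad|Y+y_\varepsilon|\le C\sqrt{\epsilon_0}.\tag{2.3}$$
It also gives $|g|_k\le C_k(1+t)^{-2}$ for $t\ge t_k$, with $t_k$ independent of $T$. Let $T\to\infty$ along a subsequence. The limit satisfies 1–3, and it is smooth at all times by persistence of regularity.

The difference of two solutions satisfying (2.3) obeys
$$\Big|\frac d{dt}|\Delta g|_2\Big|\le \frac{C\epsilon_0}{(1+t)^{2}}(|\Delta g|_2+|\Delta Y|),\qquad\frac d{dt}|\Delta Y|\ge c|\Delta Y|-C|\Delta g|_2.$$
Integrating from $t=\infty$ gives $\sup|\Delta Y|\le C\sup|\Delta g|_2$, and then $\sup|\Delta g|_2\le C\epsilon_0\sup|\Delta g|_2$. So the solution is unique. Uniqueness and compactness give 4. ∎

## 3. Admissible configurations

On $\mathbb H$ we use the coordinates
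$$s=-\log x,\qquad m=y/x.$$
Set $K=20$, $\ell(t)=\ell_0e^{t/100}$ and $L(t)=\ell(t)^2$. Define the *box*, the *wake* and the *allowed set*:
$$B_t=\{\ell<s<L,\ |m|<1\},\qquad\mathcal W=\{m\ge K\}\cup\{y\ge r_0\},$$
$$S_t=\mathcal W\cup\{m\ge0,\ s\ge\ell(t-1)\}\cup\{m\ge-\tfrac1{10},\ \ell(t)\le s\le2L(t)\}.$$
Inside the box the patch will be $\{m>h(t,s)\}$. For $\ell<s<L$ put
$$d=\min(s-\ell,L-s),\qquad\rho=\min(d,1)\,e^{-(s-\ell)^{1-\nu}},\qquad\mu=1+\log(1/\rho).$$
We measure regularity at the scale $\rho=\rho(t,s)$:
$$\|f\|_{t,s}=|f(s)|+|f'(s)|+\sup_{0<|s'-s|\le\rho/2}\frac{|f'(s')-f'(s)|}{(|s'-s|/\rho)^{1/2}}.$$
Both $\rho$ and $\mu$ change by bounded factors on $|s'-s|\le\rho/2$.

Let $\mathcal X$ be the set of pairs $(h,\omega^{\rm out})$ with the following properties.

* $h$ is continuous on $\{t\ge0,\ \ell\le s\le L\}$, with $\|h(t)\|_{t,s}\le\frac1{10}$ and $|\partial_th|\le L$.
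* $0\le\omega^{\rm out}(t)\le1$ on $\mathbb H$, $\int\omega^{\rm out}(t)\le\epsilon_0/2$, and $\omega^{\rm out}(t)$ is supported in $|z|\le1+C_Mt$.
* For every test function $\varphi$, the map $t\mapsto\int\varphi\,\omega^{\rm out}(t)$ is $C_M\|\nabla\varphi\|_\infty$-Lipschitz.

Here $C_M$ is a bound, depending only on $\theta$, for the velocity $u$ defined below. Give $\mathcal X$ the topology of locally uniform convergence in time, uniform for $h$ and weak-\* for $\omega^{\rm out}$. Then $\mathcal X$ is nonempty, convex and compact.

Given a pair in $\mathcal X$, set
$$\varpi=\mathbf 1_{\{m>h\}}\ \text{ in }B_t,\qquad\varpi=\omega^{\rm out}\mathbf 1_{S_t}\ \text{ outside }B_t.$$
Let $w$ be the velocity of $-\varpi$. Let $D_t,v,\sigma$ be given by Proposition 2 applied to the truncation
$$\varpi\big/\max\{1,(1+t)^3F[\varpi]/\epsilon_0\}.\tag{3.1}$$
Put $u=v+w-(v+w)(t,0)$. This field is bounded, log-Lipschitz, divergence free and tangent to $\partial\mathbb H$. It depends continuously on the pair. Define the *strain*
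$$\lambda(t,s)=\sigma(t)+\frac2\pi\iint_{|z'|<r_0}\frac1{1+e^{s'-s}}\,\frac{m'}{(1+m'^2)^2}\,\varpi\,dm'\,ds'.$$
It is holomorphic in $s$ near $|\operatorname{Im}s|\le1$, and $|\lambda_s|+|\lambda_{ss}|\le C$ there.

**Lemma 3.**

**(a)** *For $s\ge0$ we have $M+\frac18(\min(s,L)-\ell)_+\le\lambda\le4M+s$. Also $\lambda(t,\ell)\le\ell'/2$.*

**(b)** *For $|z|\le2r_0$ we have $|u(t,z)-\lambda(t,-\log|z|)Jz|\le C|z|+C_0M|z|^2$.*

**(c)** *In $\{s\ge\ell_0/2,\ |m|\le K\}$ the particles of $u$ obey*
$$\dot s=\lambda(t,s)+\alpha(t,s,m),\qquad\dot m=2\lambda(t,s)m+\beta(t,s,m),\tag{3.2}$$
*where $\alpha,\beta$ are bounded and log-Lipschitz in $(s,m)$ with absolute constants.*

**(d)** *Within distance $c\rho$ of $(s,h(t,s))$, the functions $\alpha,\beta$ are $C\mu$-Lipschitz. Their restrictions to the graph satisfy $\|\alpha(t,\cdot,h)\|_{t,s}+\|\beta(t,\cdot,h)\|_{t,s}\le C\mu$.*

*Proof.* (a) Replacing $(1+e^{s'-s})^{-1}$ by $\mathbf 1_{s'<s}$ changes $\lambda$ by $O(1)$. Per unit length in $s'$, the contribution to $\lambda$ is then:

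* at most $1/\pi$ everywhere;
* at most $1/(\pi K^2)$ for $s'<\ell(t-1)$;
* at least $\frac1\pi(\frac1{1+h^2}-\frac12)>0.15$ for $\ell<s'<L$;
* at least $-0.004$ for $L<s'<2L$, and nonnegative for $s'\notin[\ell,2L]$.

This gives the first claim. Since $\ell(t)-\ell(t-1)\le\ell'=\ell/100$, it also gives $\lambda(t,\ell)\le3M+C+\ell'/\pi+\ell/(400\pi)\le\ell'/2$.

(b) We use the usual expansion of the Biot–Savart law, as in [10, 17]. The region $|z'|\le2|z|$ contributes $O(|z|)$ to $w(z)-w(0)$. Elsewhere, expand the kernel to first order in $z$ and use oddness. This gives
$$w(z)-w(0)=\frac2\pi\Big(\int_{|z|<|z'|<r_0}\frac{x'y'}{|z'|^4}\,\varpi\,dz'\Big)Jz+O(|z|).$$
Now $x'y'|z'|^{-4}dz'=m'(1+m'^2)^{-2}dm'ds'$. Changing the cutoff to the one in $\lambda$ costs at most $C\int(1+\log(1+m^2))|m|(1+m^2)^{-2}dm\le C$. Add Proposition 2(2).

(c) Fix $s_0$ and put $R=u-\lambda(t,s_0)Jz$. Where $|z|\simeq x_0:=e^{-s_0}$, we have $|R|\le Cx_0$, $\operatorname{div}R=0$ and $|\operatorname{curl}R|\le1$. After rescaling by $x_0$, interior elliptic estimates show that $R$ is log-Lipschitz. Finally,
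$$\alpha=\lambda(t,s_0)-\lambda(t,s)-\frac{R_1}x,\qquad\beta=2m\big(\lambda(t,s_0)-\lambda(t,s)\big)+\frac{R_2-mR_1}x.$$

(d) Let $z_0$ be the graph point over $s_0$, and let $r=c\rho x_0$. By (c), the field $\zeta\mapsto(R(z_0+r\zeta)-R(z_0))/r$ is bounded by $C\mu$ on the unit disc. Its curl there is minus the indicator of a domain with bounded $C^{1,1/2}$ character. So it is the sum of a patch velocity as in (C1) and a harmonic field of size $C\mu$. Interior estimates and a finite covering give the claim. ∎

**Lemma 4.**

**(a)** *In $\{s\ge\ell_0/2,\ |m|\le K\}$ we have $\dot s>0$. If also $|m|\ge\delta$, then $\frac d{dt}\log|m|\ge M$.*

**(b)** *The wake $\mathcal W$ is forward invariant, and $\dot y\ge10\min(y,1)$ in it.*

**(c)** *A particle lying in $B_t$ at time $t$ was in the box at all earlier times.*

*Proof.* Part (a) follows from (3.2) and $\lambda\ge M$.

For (b), Lemma 3(b) gives $\frac d{dt}(y-Kx)>0$ on $\{m=K,\ y\le r_0\}$. It also gives $\dot y\ge My/2$ on $\{m\ge K,\ y\le r_0\}$. For $y\ge r_0$ use Proposition 2(3) and the smallness of $w$.

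For (c), we have $\dot s<\ell'$ on $s=\ell$, $\dot s\ge L/9>L'$ on $s=L$, and $m\dot m>0$ on $|m|=1$. ∎

Near $s=L$ we need to locate the stable manifold very accurately. Put $\varrho(t)=\rho(t,L-1)$, so that $\log(1/\varrho)\simeq L^{1-\nu}$.

**Lemma 5.** *There is a continuous function $\bar h(t,s)$ on $\{|s-L|\le3\}$, depending continuously on the pair in $\mathcal X$, with $|\bar h|\le\delta$ and $|\partial_s^k\bar h|\le C_k\delta\varrho^{1-k}$ for $k\ge1$. Suppose a particle is at $(s,\bar h(t,s)+\eta)$ at time $t$, where $\varrho\le\eta\le\frac14$. Then it stays in $m>-\delta$ until it reaches $m=1$, and this takes a time $\simeq\log(1/\eta)/L(t)$.*

*Proof.* Fix $t$, and write $L=L(t)$ and $\varrho=\varrho(t)$. Start a particle at $(s,m)$, with $|s-L|\le4$ and $|m|\le1$. Stop it when $|m|=1$ or at time $t+1$, whichever comes first. Let $\Sigma(s,m)$ be the final value of $m$. Exits are transversal, so $\Sigma$ is continuous in $(t,s,m)$ and in $u$. For each $s$ choose $m_0(s)$ with $\Sigma(s,m_0(s))=0$. By Lemma 4(a), this particle has $|m|\le\delta$ on $[t,t+\frac12]$.

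Along all these trajectories $L/9\le\lambda\le CL$. In particular $|m_0|\le C/L$. By Lemma 3(c), the difference of two trajectories satisfies
$$|\Delta\dot s|+|\Delta\dot m-2\lambda\Delta m|\le CL^{1-\nu}(|\Delta s|+|\Delta m|+\varrho).$$
Thus each of the two conditions $\pm\Delta m\ge\delta(|\Delta s|+\varrho)$ persists, and under it
$$\tfrac d{dt}\log|\Delta m|\simeq L.\tag{3.3}$$
Since $\delta\varrho e^{cL}>2$, it follows that $\Sigma(s',m')=\pm1$ whenever $\pm(m'-m_0(s))\ge\delta(|s'-s|+\varrho)$.

Therefore $h_0(s):=-\frac12\int_{-1}^1\Sigma(s,m)\,dm$ satisfies
$$|h_0-m_0|\le\delta\varrho,\qquad|h_0(s)-h_0(s')|\le\delta(|s-s'|+3\varrho).$$
Let $\bar h$ be the mollification of $h_0$ at scale $\varrho$. It has the stated bounds, and $|\bar h-m_0|\le5\delta\varrho$. The last assertion follows by comparing with the particle at $(s,m_0(s))$, using (3.3) and Lemma 4(a). ∎

## 4. The fixed point

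Let $a=\lambda+\alpha(t,s,h)$ and $b=\beta(t,s,h)$. A *characteristic* is a solution of $\dot s=a(t,s)$ in $\ell<s<L$. In this section a dot denotes $\partial_t+a\partial_s$.

The set $\{d\le3\}$ has an *outer layer* near $s=\ell$ and an *inner layer* near $s=L$. Put $V=\ell'$ in the outer layer and $V=L$ in the inner one. By Lemma 3(a), $-\dot d\simeq V$ and $\lambda\le CV$ in both. So every characteristic extends back to $t=0$. Once in a layer, it moves monotonically to $d=0$ within time $C/V$. We call this time interval its *passage*.

Lemma 3(a) also gives
$$\mu\le C\lambda^{1-\nu}\le C\delta\lambda\quad\text{if }d\ge\tfrac12,\qquad\int_{\rm passage}V\,dt\le C,\qquad\int_{\rm passage}\mu\,dt\le C\delta.\tag{4.1}$$
The last bound uses the integrability of $\log(1/d)$.

We now prescribe how particles leave the arc.

* Let $\Theta=\chi(d)$, where $\chi$ is smooth and nonincreasing, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Thus $\dot\Theta\ge0$.
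* Let $f=\delta$ in the outer layer and $f=\bar h+\varrho$ in the inner layer.
* Fix $\phi\in C_c^\infty((1,2);[0,1])$ equal to $1$ on $[\frac54,\frac74]$. For integers $n\ge1$ define the *ripples*
$$q_n(s)=N_n^{-2}\,\phi(L(n)-s)\sin^2(N_ns),\qquad N_n=\varrho(n)^{-\nu}.$$

Let $\iota_n$ be the Dirac mass at $t=n$, and set $G=f\dot\Theta+\sum_nq_n\iota_n$. Along each characteristic put $E(t,\tau)=\exp(2\int_\tau^t\lambda)$ and
$$h^-(t)=\int_{(t,\infty)}E(t,\tau)\,[G-(1-\Theta)b]\,d\tau,$$
$$h^+(t)=E(t,0)\,\delta\,\Theta(0)+\int_{(0,t]}E(t,\tau)\,[G+\Theta b]\,d\tau.$$
The first integrand is zero once $d\le1$. So $h^-=0$ for $d\le1$ and $h^+=0$ for $d\ge2$. Moreover
$$\dot h^-=2\lambda h^-+(1-\Theta)b-G,\qquad\dot h^+=2\lambda h^++\Theta b+G.\tag{4.2}$$
The sum $\tilde h=h^-+h^+$ is therefore continuous and solves $\dot{\tilde h}=2\lambda\tilde h+b$.

**Lemma 6.** $\|h^\pm(t)\|_{t,s}\le C\delta$.

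*Proof.* We may cut off the integral for $h^-$ at a finite time, prove bounds independent of that time, and pass to the limit.

Let $\mathsf p$ be the measure $V\,dt+\sum\iota_n$ restricted to the passage. Its mass is at most $C$. By Lemmas 3(d) and 5, the source terms in (4.2) have $\|\cdot\|_{t,s}$ norm $O(\mu+\delta\mathsf p)$. Consider, along a characteristic, an equation
$$\dot X=\Big(2\lambda+O(\mu)+\frac j2\frac d{dt}\log\rho\Big)X+O(\mu+\delta\mathsf p),\qquad j\in\{0,1\}.\tag{4.3}$$
A bound $X=O(\delta)$ propagates in two situations.

* *Backward in time, while $d\ge\frac12$.* For $t\le\tau$ we have $\rho(t)/\rho(\tau)\le2\exp\int_t^\tau a$. So the integrating factor from $\tau$ back to $t$ is at most $C\exp(-\int_t^\tau\lambda)$. Now use $\mu\le C\delta\lambda$.
* *Forward in time, within the passage.* Here $\rho(\tau)\le C\rho(t)$ for $t\le\tau$. By (4.1), the integrating factor is bounded and the source has integral $O(\delta)$.

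We use the first for $h^-$ and the second for $h^+$. Equation (4.3) with $j=0$ holds for $X=h^\pm$. Since $|a_s|\le C\mu$, it then holds for $X=\partial_sh^\pm$. Both quantities are therefore $O(\delta)$.

Next take two characteristics $s,s'$ with $|s-s'|\le\rho/2$ at the time considered, where $\rho=\rho(t,s)$. Put
$$X=\big(\partial_sh^\pm(s)-\partial_sh^\pm(s')\big)\,\big(\rho/|s-s'|\big)^{1/2}.$$
As long as $|s-s'|\le\rho/2$, we have $\frac d{dt}\log|s-s'|=O(\mu)$, and (4.3) holds with $j=1$.

For $h^-$, follow the pair forward until $|s-s'|=\rho/2$, or $d=\frac12$, or the cutoff time. For $h^+$, follow it backward until $|s-s'|=\rho/2$, or $d=3$, or $t=0$. At each such endpoint $X=O(\delta)$. Propagating this bound finishes the proof. ∎

For small $\delta$ it follows that $\|\tilde h\|_{t,s}\le\frac1{10}$ and $|\partial_t\tilde h|\le L$. Note also that $\tilde h(0,s)=\delta$ where $d\le1$.

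Fix a smooth convex domain $\mathcal R$ in the $(s,m)$ plane with
$$[\ell_0,L(0)]\times(\delta,1]\subset\mathcal R\subset(\ell_0-1,L(0)+1)\times(\delta,2).$$
Let $\Omega_0$ be obtained from $\mathcal R$ by replacing the boundary segment $[\ell_0,L(0)]\times\{\delta\}$ with the graph of $\tilde h(0,\cdot)$. This is a Jordan domain compactly contained in $\mathbb H$, of area at most $Ce^{-2\ell_0}$. Let $\Omega_t$ be its image under the flow of $u$.

The map $(h,\omega^{\rm out})\mapsto(\tilde h,\mathbf 1_{\Omega_t})$ sends $\mathcal X$ into itself. It is continuous. Indeed, $u,\lambda,a,b,\bar h$ and the flows depend continuously on the pair, and the integrals defining $h^-$ have uniformly small tails. By the Schauder–Tychonoff theorem there is a fixed point. **From now on $h=\tilde h$ and $\omega^{\rm out}=\mathbf 1_{\Omega_t}$.**

## 5. The fixed point solves the Euler equations

By (3.2), each characteristic now gives a particle trajectory $(s(t),m(t))$, with $m(t)=h(t,s(t))$. Lemma 4(c) then implies
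$$\Omega_t\cap B_t=\{m>h\}\cap B_t.\tag{5.1}$$

Along a characteristic, (4.2) gives
$$\frac d{dt}(h^+-\Theta m)=2\lambda(h^+-\Theta m)+(f-m)\dot\Theta+\sum_n q_n\iota_n.$$
The quantity $h^+-\Theta m$ vanishes once $d\le1$. So every characteristic that leaves the box satisfies
$$\Theta(0)\,(m(0)-\delta)+\int E(0,\tau)\,(m-f)\,\dot\Theta\,d\tau=\sum_nE(0,n)\,q_n(s(n))\ge0.\tag{5.2}$$
Hence either $m(0)\ge\delta$, or $m\ge f$ at some time when $1\le d\le2$.

**The patch stays in $S_t$.** Suppose a particle has $m\ge\delta$ and $s\ge\ell(t_1)-1$ at some time $t_1$. By Lemma 4(a) it enters $\mathcal W$ by time $t_1+\frac12$, and $s$ increases until then. By Lemma 4(b), it lies in $S_t$ for all $t\ge t_1$.

This covers the part of $\partial\Omega_0$ outside the box. By (5.2), it also covers graph particles that leave through $s=\ell$, and those that leave through $s=L$ and have $m(0)\ge\delta$.

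Any other graph particle leaving through $s=L$ has $m\ge\bar h+\varrho$ at some time in its passage. By Lemma 5 it then reaches $m=1$ within time $CL^{-\nu}$. Meanwhile $m>-\delta$ and $\ell\le s\le2L$, and afterwards the previous argument applies.

Thus $\partial\Omega_t\subset S_t$. Every point of $\Omega_t$ lies vertically above a boundary point, and $S_t$ is invariant under upward translation. So $\Omega_t\subset S_t$. Together with (5.1), this gives $\varpi=\mathbf 1_{\Omega_t}$.

**The truncation (3.1) is inactive.** Let $A=|\Omega_0|$ and $I(t)=\int_{\Omega_t}x$. At time $t/2$, all of the patch except an area $Ce^{-t}$ lies in $\mathcal W\cap\{y\ge e^{-t/2}\}$. By Lemma 4(b), those particles have $y\ge t$ at time $t$. Therefore
$$F[\varpi](t)\le\min(A,Ce^{-t})+(1+t)^{-3}I(t).$$

Since $\mathsf G$ is symmetric and invariant under vertical translation, $\int_{\Omega_t}w_1=0$. Also $|v_1|\le C(M)\,x(1+|z|)^{-3}$ on $\{y\ge-r_0\}$. Hence $\dot I=\int_{\Omega_t}v_1\le C(M)F[\varpi]$. As $I(0)\le A$, Gronwall's inequality gives
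$$F[\varpi](t)\le C(M)\sqrt A\,(1+t)^{-3}.$$
For large $\ell_0$ this implies (2.1).

So $\theta\mathbf 1_{D_t}-\mathbf 1_{\Omega_t}$ is transported by its own velocity minus the vertical vector $(v+w)(t,0)$. After a time-dependent vertical translation, its odd extension is the Yudovich solution with initial vorticity of the form in Theorem 1. The four closures are disjoint. We continue to work in the moving frame.

## 6. The boundary is smooth

So far $h(0,\cdot)$ is only known to be $C^{1,1/2}$. It is constant where $d\le1$. We prove that it is $C^\infty$ by constructing almost holomorphic extensions, a criterion in the spirit of Dyn'kin [12].

### 6.1 A complexified flow

Regard $u$ as the complex-valued function $u_1+iu_2$. To $(x,y)\in\mathbb C^2$ associate the two physical points $z_1=x+iy$ and $z_2=\bar x+i\bar y$. Then $(z_1,\bar z_2)$ are holomorphic coordinates on $\mathbb C^2$. Consider the system
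$$\dot z_1=u(t,z_2),\qquad\dot z_2=u(t,z_1)+\tfrac i2(z_1-z_2).\tag{6.1}$$
For an analytic boundary, (6.1) describes the motion of two points related by Schwarz reflection. We need only the following two properties.

First, on $\mathbb R^2$, where $z_1=z_2$, it is the particle flow. Second, $\partial_zu=\frac i2\operatorname{curl}u$. Near the origin, $u$ is therefore antiholomorphic off the patches, and $u+\frac i2z$ is antiholomorphic in $\Omega_t$. So *near the graph, (6.1) is holomorphic wherever $z_1\in\Omega_t$ and $z_2\notin\overline{\Omega_t}$.*

The linear field $\lambda_0Jz=-\lambda_0\bar z$ contributes $\dot x=-\lambda_0x$, $\dot y=\lambda_0y$ to (6.1). In the complex coordinates $s=-\log x$, $m=y/x$, the system thus has the form (3.2). By the proof of Lemma 3(d), the extended $\alpha,\beta$ are bounded and $C\mu$-Lipschitz in the complex ball of radius $c\rho$ about each graph point. They are holomorphic near each point of this ball at which
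$$\operatorname{Im}s<0,\qquad|m-h(t,\operatorname{Re}s)|\le\tfrac1{10}|\operatorname{Im}s|.\tag{6.2}$$
Indeed, $z_1=x(1+im)$ is then the graph point over $\operatorname{Re}s$ rotated counterclockwise by the angle $|\operatorname{Im}s|$, up to a relative error $\frac1{10}|\operatorname{Im}s|$. Likewise $z_2$ is that point rotated clockwise. Since $|h|+|h_s|\le\frac1{10}$, they lie strictly above and strictly below the graph, respectively.

### 6.2 A complex boundary value problem

Fix $s_*$ with $d(0,s_*)\ge\frac34$, an integer $k$, and a small $r>0$. All estimates below are uniform in $s_*$.

Let $s^0(t)$ be the characteristic starting at $s_*$, and let $t_e\le\infty$ be the time when it reaches $d=\frac12$. A superscript $0$ denotes evaluation along it. Put $W^0=(s^0,h^-,h^+)$ and
$$\Gamma(t)=\int_0^t\lambda^0,\qquad\Phi(t)=C_1\int_0^t\mu^0+\sup_{[0,t]}\mu^0,$$
where $C_1$ is a large absolute constant.

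We have $\ell(t)\le s^0(t)\le L(0)+2\Gamma(t)$, so $t\le C'\log(2+\Gamma)$. Here $C'$ may depend on the parameters. By (4.1) and Hölder's inequality, $\int_0^t\mu^0\le Ct^\nu\Gamma^{1-\nu}$. Also $\mu^0\le C(s^0)^{1-\nu}$. Hence
$$\Phi\le C'(1+\Gamma)^{1-\nu/2}.\tag{6.3}$$

Let $T\le t_e$ be the largest time with $\Phi(T)\le\frac15\log(1/r)$. It is finite, and $\rho^0\ge r^{1/5}$ on $[0,T]$. We work in the *tube*
$$|W-W^0(t)|\le r^{1/2},\qquad W=(s,m^-,m^+)\in\mathbb C^3,\quad 0\le t\le T.$$

Extend $\Theta,\Theta_t,\Theta_s,f,q_n$ to complex $s$ by their Taylor polynomials of degree $k$ at $\operatorname{Re}s$. In the tube, $|\operatorname{Im}s|/\rho^0\le r^{3/10}$. So for small $r$ the extensions keep their sup and Lipschitz bounds, up to absolute factors. Their $\bar\partial$ derivatives are $O_k(r^{3k/10})$, with an extra factor $V$ for $\Theta_t$.

With $m=m^-+m^+$ and $G=f(\Theta_t+(\lambda+\alpha)\Theta_s)+\sum q_n\iota_n$, consider
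$$\begin{gathered}\dot s=\lambda+\alpha,\qquad\dot m^-=2\lambda m^-+(1-\Theta)\beta-G,\qquad\dot m^+=2\lambda m^++\Theta\beta+G,\\ s(0)=\zeta,\qquad m^+(0)=\delta\,\Theta(0,s(0)),\qquad m^-(T)=h^-(T,\operatorname{Re}s(T)).\end{gathered}\tag{6.4}$$
By (4.2), real characteristics in the tube give solutions $(s,h^-,h^+)$.

Write the last two differential equations as $\dot m^\pm=2\lambda^0m^\pm+g^\pm$. In the tube, $\lambda+\alpha$ is $C\mu^0$-Lipschitz and $g^\pm$ is $C(\mu^0+\delta\mathsf p)$-Lipschitz. The boundary data for $m^\pm$ are $C\delta$-Lipschitz. Before the passage of $s^0$ we have $m^+=0$, and we set $g^+=0$ there. Extend all these functions beyond the tube by composing with the nearest-point retraction.

Write Duhamel's formula backward for $m^-$ and forward for $m^+$. The kernel is $e^{2\Gamma(t)-2\Gamma(\tau)}$. For $t_0\in[0,T]$ use the norm
$$\|W\|_{t_0}=\sup_te^{-|\Gamma(t)-\Gamma(t_0)|}|W(t)|.$$
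By (4.1), both Duhamel maps are $C\delta$-Lipschitz in this norm. So is the map $W\mapsto\int_{t_0}^t(\lambda+\alpha)$.

Taking $t_0=0$, the contraction principle gives a unique solution for each $\zeta$. For two solutions and any $t_0$ we get $\|\Delta W\|_{t_0}\le2|\Delta s(t_0)|$. Therefore
$$|\Delta m^\pm(t)|\le C\delta|\Delta s(t)|,\qquad|\Delta\dot s|\le C_1\mu^0|\Delta s|.\tag{6.5}$$
In particular, the values of $|\Delta s|$ at any two times differ by a factor of at most $e^{\Phi(T)}\le r^{-1/5}$.

Let $|\zeta-s_*|\le r$. Then $|s-s^0|\le r^{4/5}$, so the retraction is inactive. For any $t$, the real characteristic through $(t,\operatorname{Re}s(t))$ stays within $r^{3/5}$ of $s^0$ on $[0,T]$. It therefore also gives a solution in the tube. Comparing the two solutions by (6.5) yields
$$|m(t)-h(t,\operatorname{Re}s(t))|\le C\delta|\operatorname{Im}s(t)|.$$
The same comparison shows that $\operatorname{Im}s(t)$ can vanish only if $\zeta$ is real. So (6.2) holds on all of $[0,T]$ whenever $\operatorname{Im}\zeta<0$.

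### 6.3 Conclusion

For $\operatorname{Im}\zeta<0$, all the data in (6.4) are $C^1$ near the solution. Hence $W$ is $C^1$ in $\zeta$, and $|\nabla_\zeta W|\le Cr^{-1/5}$.

Apply $\partial_{\bar\zeta}$ to the integral equations. The terms containing $\partial_{\bar\zeta}W$ are absorbed by the contraction estimate. The functions $\lambda,\alpha,\beta$ are holomorphic along the solution. The remaining terms thus come only from the Taylor extensions and the terminal condition, and
$$\|\partial_{\bar\zeta}W\|_0\le C_kr^{-1/5}\big(r^{3k/10}+\mathbf 1_{T<t_e}\,e^{-\Gamma(T)}\big).$$
The terminal term is absent when $T=t_e$, because $h^-$ vanishes near $d=\frac12$. If $T<t_e$, then $\Phi(T)=\frac15\log(1/r)$. In that case (6.3) shows that $e^{-\Gamma(T)}$ is smaller than any power of $r$ as $r\to0$.

Given $j$, choose $k$ large. The function $H(\zeta)=m(0)$ is Lipschitz on the closed lower half-disc $|\zeta-s_*|\le r$. It equals $h(0,\cdot)$ on the diameter, and $|\bar\partial H|\le C_jr^j$. Extend it by $H(\bar\zeta)=\overline{H(\zeta)}$ and subtract the Cauchy transform of $\bar\partial H$. The result is holomorphic on the disc, bounded by $1$, and within $C_jr^j$ of $h(0,\cdot)$ on the diameter.

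By Cauchy's estimates, $h(0,\cdot)$ is then within $C_jr^j$ of a polynomial of degree $j-1$ on $|s-s_*|\le r^2$. So its $j$-th differences with step $\tau$ are $O(|\tau|^{j/2})$, uniformly in $s_*$. By the finite-difference characterization of Hölder–Zygmund spaces [13], $h(0,\cdot)\in C^i$ for every $i<j/2$.

Since $j$ is arbitrary, $\partial\Omega_0$ is $C^\infty$. By (C2), so is $\partial\Omega_t$ for every $t$.

## 7. Growth

**Distance and curvature.** By (5.1), $\partial\Omega_t$ contains a point with $x=x_t:=e^{1-L(t)}$. Hence
$$\operatorname{dist}(\Omega_t,\Omega_t^*)\le2x_t.$$
At that point $|dy/dx|=|h-h_s|\le\frac1{10}$. Follow the boundary to the left for arclength $2x_t$. If the tangent turned by less than $\frac12$, the curve would cross $x=0$. So
$$\max_{\partial\Omega_t}|\text{curvature}|\ge\frac1{4x_t}.$$
Since $L(t)=\ell_0^2e^{t/50}$, this proves two of the three claims.

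**Perimeter.** Fix a large integer $n$, and write
$$L=L(n),\qquad P=\log(1/\varrho(n))\simeq L^{1-\nu},\qquad N=N_n=e^{\nu P}.$$
At time $n$, mark the graph particles with $s\in\frac\pi{2N}\mathbb Z$ and $L-s\in[\frac54,\frac74]$. They alternate between *troughs*, where $q_n=0$, and *crests*, where $q_n=N^{-2}$. They bound at least $N/4$ arcs of the boundary with disjoint interiors. We show that the endpoints of each arc separate.

The passage of a marked particle lasts $O(1/L)$, so it contains no integer other than $n$. On it, $\dot\Theta\,d\tau$ is a probability measure and $E(\tau,n)\simeq1$. By (5.2) and the mean value theorem, at some time $\tau=n+O(1/L)$,
$$m-\bar h=\varrho(\tau)+E(\tau,n)\,q_n(s(n)).$$
This is $\simeq e^{-P}$ for a trough and $\simeq e^{-2\nu P}$ for a crest.

Let $\xi_{\rm tr}=-\log|z|$ for a trough and $\xi_{\rm cr}=-\log y$ for a crest. By Lemma 5, a trough stays in $|m|\le1$ until the time $t_1=n+cP/L$. Since $s$ increases there,
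$$\xi_{\rm tr}(t_1)\ge L-3.$$

A crest reaches $m=1$ by time $n+C\nu P/L$, with $s\le L+C\nu P$. It then stays in $m\ge1$. By Lemma 3(b), as long as the respective depths exceed $\log M$,
$$\dot\xi_{\rm cr}=-\lambda(t,\xi_{\rm cr})+O(1),\qquad\dot\xi_{\rm tr}\ge-\lambda(t,\xi_{\rm tr})-C.\tag{7.1}$$
Up to time $t_1$, Lemma 3(a) gives $\dot\xi_{\rm cr}\le-L/10$ while $\xi_{\rm cr}\ge0.9L$. For small $\nu$ it follows that
$$L/2\le\xi_{\rm cr}(t_1)\le L-cP.$$

Since $|\lambda_s|\le C$, (7.1) gives, while $\xi_{\rm tr}\ge\xi_{\rm cr}$,
$$\frac d{dt}(\xi_{\rm tr}-\xi_{\rm cr})\ge-C_2(\xi_{\rm tr}-\xi_{\rm cr}+1),$$
with an absolute constant $C_2\ge1$. Put $\tau_n=(\log L)/(2C_2)$. On $[t_1,n+\tau_n]$, the bound $\lambda\le4M+s$ gives $\xi_{\rm cr}\ge c\sqrt L$, so (7.1) remains valid. On that interval we obtain
$$\xi_{\rm tr}-\xi_{\rm cr}\ge cPL^{-1/2}-1\ge1.$$
Each crest is therefore at distance at least $\frac12e^{-\xi_{\rm cr}}$ from each trough.

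On the same interval $\ell(t)\le L^{0.51}$, and Lemma 3(a) gives $\dot\xi_{\rm cr}\le-\frac18(\xi_{\rm cr}-L^{0.51})$. Hence, for $t\in[n+\tau_n/2,\,n+\tau_n]$,
$$\xi_{\rm cr}(t)\le CL^{1-1/(32C_2)}.$$
We choose $\nu<1/(32C_2)$, which is permitted because $C_2$ is absolute. The right side is then $o(P)$ as $n\to\infty$. Summing over the arcs,
$$\operatorname{length}(\partial\Omega_t)\ge\frac N8\,e^{-o(P)}\ge e^{\nu P/2}\qquad\text{for }t\in[n+\tau_n/2,\,n+\tau_n].$$

Finally, $\tau_n$ is an increasing affine function of $n$. So these intervals cover all large times, and $t\le Cn$ on the $n$-th one when $n$ is large. Since $P\ge e^{n/100}$ for large $n$, the perimeter is at least $e^{e^{ct}}$ for all large $t$. This proves Theorem 1. ∎

## References

1. D. M. Ambrose, F. Hadadifard, J. P. Kelliher, *Contour dynamics and global regularity for periodic vortex patches and layers*, arXiv preprint (2022).
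2. H. Bahouri, J.-Y. Chemin, *Équations de transport relatives à des champs de vecteurs non-lipschitziens et mécanique des fluides*, Arch. Ration. Mech. Anal. 127 (1994).
3. A. L. Bertozzi, P. Constantin, *Global regularity for vortex patches*, Comm. Math. Phys. 152 (1993).
4. J. Brownfield, *Stability of the Rankine vortex and perimeter growth in vortex patches*, arXiv:2511.09772.
5. X. Chen, Z. Zhang, *Double exponential growth for the Euler equation on the whole plane*, arXiv:2611.11705.
6. J.-Y. Chemin, *Persistance de structures géométriques dans les fluides incompressibles bidimensionnels*, Ann. Sci. École Norm. Sup. 26 (1993).
7. K. Choi, I.-J. Jeong, *Growth of perimeter for vortex patches in a bulk*, arXiv:2009.02049.
8. K. Choi, I.-J. Jeong, *Infinite growth in vorticity gradient of compactly supported planar vorticity near Lamb dipole*, Nonlinear Anal. Real World Appl. 65 (2022).
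9. K. Choi, I.-J. Jeong, D. Lim, *Stability of monotone, non-negative, and compactly supported vorticities in the half cylinder and infinite perimeter growth for patches*, arXiv:2205.04696.
10. S. A. Denisov, *The sharp corner formation in 2D Euler dynamics of patches: infinite double exponential rate of merging*, Arch. Ration. Mech. Anal. 215 (2015); arXiv:1201.2210.
11. T. D. Drivas, T. M. Elgindi, I.-J. Jeong, *Twisting in Hamiltonian flows and perfect fluids*, arXiv:2305.09582.
12. E. M. Dyn'kin, *The pseudoanalytic extension*, J. Anal. Math. 60 (1993).
13. R. A. DeVore, G. G. Lorentz, *Constructive Approximation*, Springer, 1993.
14. T. Hmidi, J. Mateu, *Existence of corotating and counter-rotating vortex pairs for active scalar equations*, Comm. Math. Phys. 350 (2017).
15. I.-J. Jeong, Y. Yao, T. Zhou, *Superlinear gradient growth for 2D Euler equation without boundary*, arXiv:2507.15739.
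16. A. Kiselev, C. Li, *Global regularity and fast small scale formation for Euler patch equation in a smooth domain*, Comm. Partial Differential Equations 44 (2019).
17. A. Kiselev, V. Šverák, *Small scale creation for solutions of the incompressible two-dimensional Euler equation*, Ann. of Math. 180 (2014).
18. A. J. Majda, A. L. Bertozzi, *Vorticity and Incompressible Flow*, Cambridge University Press, 2002.
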